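# The Cluster-Greedy Spanner is Existentially Optimal for Transport-Closed Families of Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The greedy spanner is existentially optimal for graph families closed under edge removal, and nearly so for doubling metrics. In high-dimensional geometry it can be polynomially denser than necessary. The better constructions there are tailored to particular norms, and their lower bounds apply only to paths of two hops.

We determine the optimal tradeoff for every family of finite metrics closed under subspaces, scaling, $\ell_p$-products and optimal matching of point clouds. Up to a universal constant, the stretch needed for $O(n^{1+1/k})$ edges, or for lightness $O(n^{1/k})$, is the distance that a stationary random walk with unit steps can travel in $k$ steps in the family. One polynomial-time greedy algorithm attains this bound for all such families, given only the distances. The lower bound is unconditional and allows any number of hops. For size it also allows Steiner points and arbitrary data structures.

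The upper bound needs no closure assumption. Every metric of Markov type $q$ gets stretch $O(k^{1/q})$, and $\log n$ may be replaced by the doubling dimension. Consequently, the optimal stretch is $\Theta(\sqrt k)$ for Wasserstein-2 space, flat tori and nonnegatively curved spaces.

## 1 Introduction

**1.1 Spanners and Existential Optimality.** Let $(X,\delta)$ be an $n$-point metric space. A graph $H$ on $X$, with edges weighted by $\delta$, is a *$t$-spanner* if $\delta_H(x,y)\le t\,\delta(x,y)$ for all $x,y$. The parameter $t$ is its *stretch*. Its *size* is its number of edges, and its *lightness* is its weight divided by that of a minimum spanning tree (MST).

The greedy algorithm of Althöfer et al. [ADDJS93] gives stretch $2k-1$ with $O(n^{1+1/k})$ edges. Chechik and Wulff-Nilsen [CW18] obtained lightness $O(n^{1/k})$ at slightly larger stretch. Filtser and Solomon [FS20] showed that on any graph family closed under edge removal, the worst output of the greedy algorithm is no worse than the worst optimal spanner. They called this *existential optimality*, and proved an approximate version for doubling metrics. Their argument does not require knowing what the optimum is.

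This fails in high dimension. On a regular simplex with unfavorable tie-breaking, the greedy $t$-spanner has $n^{1+\Omega(1/t)}$ edges [KP26, Appendix B]. Yet every Euclidean set has an $O(t)$-spanner with $\tilde O(n^{1+1/t^2})$ edges [HIS13].

> **Question 1.** Is there a single algorithm that is existentially optimal for metric families in which the greedy bound can be beaten?

**1.2 Spanners for High-Dimensional Metrics.** The construction of Har-Peled, Indyk and Sidiropoulos [HIS13] uses locality-sensitive hashing. Filtser and Neiman [FN22] treated $\ell_q$ for $1<q\le2$ and added lightness bounds, which Le and Solomon [LS23] improved. Krauthgamer, Petruschka and Sapir [KPS25] obtained stretch $O_q(\sqrt k)$ with $\tilde O(n^{1+1/k})$ edges for $q>2$. These constructions rely on partitions designed for the norm at hand, and they lose logarithmic factors.

The Euclidean bound is optimal for spanners whose paths have two hops [HIS13, KP26]. That proof does not extend to three hops, because its hard instance then has a near-linear spanner [KP26]. For Wasserstein distances and spaces of nonnegative curvature, we know of no earlier improvement on the general bound.

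> **Question 2.** Which property of a family of metrics determines its tradeoff between stretch, size and lightness when the number of hops is unrestricted?

**1.3 Our Contribution.** We answer both questions for a broad class of families. Write $\mathrm{sp}_X(k)$, the *speed* of $X$, for the largest expected distance that a stationary random walk in $X$ covers within $k$ steps, in units of its longest step. For a family $\mathcal F$, let $\mathrm{sp}_{\mathcal F}$ be the supremum over its members.

1. **Slow walks give good spanners.** The *cluster-greedy* algorithm repeatedly connects the densest cluster of pairs that still need a path. On every $n$-point metric it achieves stretch $O(\mathrm{sp}_X(k))$ with $O(n^{1+1/k})$ edges and lightness $O(n^{1/k})$ (Corollary 1). If the doubling dimension is $d$, the factor $n^{1/k}$ becomes $2^{d/k}$.

2. **Fast walks give hard instances.** If $\mathcal F$ is *transport-closed*, as defined below, then any fast walk in any member can be turned into an $n$-point member with no good spanner. Thus $\Theta(\mathrm{sp}_{\mathcal F}(k))$ is the optimal stretch, and cluster-greedy attains it (Theorem 4). This answers Questions 1 and 2 for these families.

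3. **Concrete tradeoffs follow.** For $1\le k\le\log n$, size $O(n^{1+1/k})$ and lightness $O(n^{1/k})$, we obtain the following (Corollaries 2 and 3).

| Metrics | Stretch |
|---|---|
| Wasserstein-$q$ distance over $\ell_q$, $1\le q\le2$ | $\Theta(k^{1/q})$ |
| Flat tori; Alexandrov spaces of nonnegative curvature | $\Theta(\sqrt k)$ |
| $L_q$ and Schatten classes $S_q$, $q\ge2$ | $O(\sqrt{qk})$ |
| Uniformly smooth norms of power type $q$ | $O(k^{1/q})$, constant depending on the norm |
| $\ell_2$-products of trees | $O(\sqrt k)$ |

**Transport-closed families.** Fix $p\in[1,\infty)$. The *$\ell_p$-product* of $X$ and $X'$ has metric $(\delta^p+\delta'^p)^{1/p}$. The *symmetric power* $\mathrm{Sym}^m(X)$ consists of the multisets of $m$ points of $X$, with the matching distance
$$\min_{\pi\in S_m}\Big(\frac1m\sum_{i=1}^m\delta(x_i,y_{\pi(i)})^p\Big)^{1/p}.$$
A family of finite metric spaces, taken up to isometry, is *transport-closed* if it contains a two-point space and, for some $p$, is closed under subspaces, scaling, $\ell_p$-products and symmetric powers. One example is the family of all finite metrics. Another consists of the finite subsets of Euclidean spaces modulo finite isometry groups. Every metric space generates such a family for each $p$. No constant in our main theorem depends on the family or on $p$.

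**What is not proved.** Our optimality holds up to a constant factor in the stretch, whereas the theorem of [FS20] for graph families is exact. Also, subsets of Euclidean space are not closed under symmetric powers. For them, and for the last three rows of the table, we prove only upper bounds. In particular, we do not settle the question of [KP26] on Euclidean spanners. We show that the Euclidean upper bound is tight once the space is made periodic.

**1.4 Related Work.** Markov type is due to Ball [Bal92], and Linial, Magen and Naor [LMN02] related it to girth. Random walks are used to derive hash functions in [KP26], and nonlinear spectral gaps are used for that purpose in [ANNRW18]. Our clustering lemma combines the entropy-increment method for random walks (see [BDKY15]) with threshold rounding as in [KT02]. Choosing densest stars greedily goes back to Kortsarz and Peleg [KP94]. The count of net points follows [HIS13, KP26], and the lightness proof is a variant of the potential method of [CW18, BLW19, LS23].

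On the lower-bound side, Andoni, Naor and Neiman [ANN18] showed that Wasserstein-$p$ space almost isometrically contains the $1/p$-snowflake of every finite metric. They also lifted Markov chains to bound its Markov type; see also [Zol18]. Our Lemma 6 is a simple version of their embedding, built from homology covers [AGS12, Ost12] and quotients by codes [KN06]. The main new steps are Lemma 2, which turns slow walks into clusters, and Lemma 7, which turns an arbitrary fast walk into a hard instance.

**1.5 Organization.** Section 2 contains definitions and the algorithm. Section 3 analyzes one distance scale, and Section 4 combines the scales. Section 5 proves optimality. Section 6 derives the concrete bounds.

## 2 Preliminaries

Logarithms and entropies are in base 2, and $B(z,r)$ is a closed ball. A space has *doubling dimension* at most $d$ if every ball is covered by $2^d$ balls of half the radius. We assume $d\ge1$. For $n\ge2$ points one can take $d=\log n$.

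For a vertex set $S$ in a graph, $e(S)$ is the number of edges inside $S$, and $\mathrm{vol}(S)$ is the sum of the degrees in $S$. A *Steiner $t$-spanner* of $X$ is any weighted graph $H$ whose vertex set contains $X$ and that satisfies $\delta\le\delta_H\le t\delta$ on $X$.

**Theorem 1 ([KRY95]).** *Given a finite metric space $S$ and a root $z\in S$, one can find in polynomial time a spanning tree of weight at most $3\,w(\mathrm{MST}(S))$ in which each $x$ is at distance at most $2\delta(z,x)$ from $z$.*

We call this a *shallow-light tree*.

### 2.1 Speed and Markov Type

An *$r$-graph* in $X$ is a nonempty graph without isolated vertices, whose vertices are points of $X$ and whose edges have length at most $r$. Its *stationary walk* $Z_0,Z_1,\dots$ is the simple random walk with $Z_0$ chosen proportionally to degree. Define
$$\mathrm{sp}_X(k)=\sup\ \frac{\mathbb E\,\delta(Z_0,Z_j)}{r},$$
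where the supremum is over all $r$, all $r$-graphs in $X$ and all $1\le j\le k$. Stationarity and the triangle inequality give the following.

**Observation 1.** *The functions $\mathrm{sp}_X$ and $\mathrm{sp}_{\mathcal F}$ are nondecreasing and subadditive, and $1\le\mathrm{sp}(k)\le k$.*

A space has *Markov type $q$ with constant $M$* if
$$\mathbb E\,\delta(f(Z_0),f(Z_j))^q\le M^q\,j\;\mathbb E\,\delta(f(Z_0),f(Z_1))^q$$
for every finite stationary reversible Markov chain $Z$, every map $f$ from its states to the space, and every $j$. This property passes to $\ell_q$-products with the same constant. It implies $\mathrm{sp}_X(k)\le Mk^{1/q}$ for every finite subset $X$. The next theorem is used only in Section 6.

**Theorem 2 ([Bal92, BCL94, NPSS06, Oht09]).** *Hilbert space has Markov type 2 with constant 1. Trees and Alexandrov spaces of nonnegative curvature have Markov type 2 with a universal constant. For $q\ge2$, the spaces $L_q$ and $S_q$ have Markov type 2 with constant $O(\sqrt q)$. A normed space with modulus of smoothness of power type $q\in(1,2]$ has Markov type $q$.*

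### 2.2 The Cluster-Greedy Spanner

The first procedure handles one scale $r$ on a subset $Y\subseteq X$.

> **Algorithm 1.** `Cover`$(Y,r,t)$
> 1. Let $G$ be the graph on $Y$ joining the pairs at distance at most $r$. Scan its vertices by nonincreasing degree. Call $u$ a *hub*, and put $h(u)=u$, if its closed neighborhood is disjoint from those of the earlier hubs. Otherwise, let $h(u)$ be an earlier hub whose closed neighborhood meets that of $u$, and output the edge $\{u,h(u)\}$.
> 2. For $j\ge0$, let $G_j$ be the simple graph on the hubs of degree at least $2^j$ with an edge $\{h(u),h(v)\}$ whenever $uv\in G$, $h(u)\ne h(v)$ and $2^j\le\min(\deg u,\deg v)<2^{j+1}$.
> 3. For each $j$, while $G_j$ has an edge, do the following. Among all $z\in X$ and nonempty $S\subseteq V(G_j)\cap B(z,80tr)$, choose $S$ maximizing $e(S)/|S|$ and connected in $G_j$. Output a shallow-light tree on $S$, and delete from $G_j$ the edges inside $S$.

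A densest set can be found in polynomial time [Gol84], and one of its components is equally dense.

Scale $X$ so that all nonzero distances exceed 1. Put $N_0=X$, and let $N_i$ be a maximal subset of $N_{i-1}$ with pairwise distances greater than $2^i$. Set $r_i=2^{i+3}$ and $\beta=644$.

> **Algorithm 2.** `Cluster-Greedy`$(X,t)$
> 1. Let $H$ be an MST of $X$.
> 2. For $i=0,1,\dots$ while $|N_i|>1$, do the following. Call a pair $x,y\in N_i$ *unresolved* if $\delta(x,y)\le r_i$ and $\delta_H(x,y)>18\beta t r_i$. Let $Y_i$ be the set of points in unresolved pairs. Add the output of `Cover`$(Y_i,r_i,t)$ to $H$.

Both algorithms run in polynomial time and use only the distances.

## 3 The Basic Clustering Proof

Throughout Sections 3 and 4, $X$ has doubling dimension at most $d$, the integer $k$ is positive, and
$$\eta=2^{-6-24d/k}.$$

The idea is that a slow walk retains most of its information about where it started. At some step it therefore forgets very little, and the conditional distributions at that step reveal a cluster.

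**Lemma 2.** *Let $Q$ be a graph in $X$ whose stationary walk satisfies $\mathbb E\,\delta(Z_0,Z_j)\le\lambda$ for all $j\le k$. Then some nonempty $S\subseteq V(Q)$, contained in a ball of radius $16\lambda$, has $2e(S)\ge\eta\,\mathrm{vol}(S)$.*

*Proof.* Take a maximal subset of $X$ with pairwise distances greater than $\lambda$, and call it the net. Let $W$ be a net point within distance $\lambda$ of $Z_0$, chosen as a function of $Z_0$. Then $\mathbb E\,\delta(W,Z_j)\le2\lambda$ for $0\le j\le k$.

Let $I$ be the least nonnegative integer with $\delta(W,Z_k)\le2^I\lambda$. Since $I\le\delta(W,Z_k)/\lambda$, we have $\mathbb E I\le2$. Comparison with the distribution $2^{-(i+1)}$ gives $\mathsf H(I)\le\mathbb E(I+1)\le3$. A ball of radius $2^i\lambda$ contains at most $2^{d(i+1)}$ net points. Hence
$$\mathsf H(W\mid Z_k)\le\mathsf H(I)+d\,\mathbb E(I+1)\le6d.$$
As $\mathsf H(W\mid Z_0)=0$, some $j<k$ satisfies $\mathsf H(W\mid Z_{j+1})-\mathsf H(W\mid Z_j)\le6d/k$.

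Write $x=Z_j$ and $y=Z_{j+1}$, and define
$$p_u(w)=\Pr[W=w\mid Z_j=u],\qquad q_u(w)=\Pr[W=w\mid Z_{j+1}=u].$$
Put $U=q_y(W)/p_x(W)$. The choice of $j$ says that $\mathbb E\log(1/U)\le6d/k$. By the Markov property, $W$ has law $p_x$ given $(x,y)$, so $\mathbb EU\le1$. Since $(\log U)_+\le U$, we obtain
$$\mathbb E\,(\log(1/U))_+\le1+6d/k.$$
Markov's inequality now gives $\Pr[U<4\eta]\le1/4$. It also bounds the probability of each of the events $\delta(W,x)>16\lambda$ and $\delta(W,y)>16\lambda$ by $1/8$. Thus, with probability at least $1/2$,
$$q_y(W)\ge4\eta\,p_x(W)\quad\text{and}\quad x,y\in B(W,16\lambda).\tag{1}$$

Let $g_w(u)=\max(p_u(w),q_u(w))$ for $u\in B(w,16\lambda)$, and let $g_w(u)=0$ otherwise. Whenever $(x,y,w)$ satisfies (1), we have $\min(g_w(x),g_w(y))\ge4\eta\,p_x(w)$. Therefore
$$\mathbb E\sum_w\min(g_w(x),g_w(y))\ge2\eta,\qquad\text{while}\qquad\mathbb E\sum_wg_w(x)\le2.$$
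For $\theta>0$, put $S_{w,\theta}=\{u:g_w(u)>\theta\}$. The two left-hand sides equal
$$\sum_w\int_0^\infty\Pr[x,y\in S_{w,\theta}]\,d\theta\qquad\text{and}\qquad\sum_w\int_0^\infty\Pr[x\in S_{w,\theta}]\,d\theta.$$
So some nonempty $S=S_{w,\theta}$ has $\Pr[x,y\in S]\ge\eta\Pr[x\in S]$. If $Q$ has $m$ edges, these two probabilities are $e(S)/m$ and $\mathrm{vol}(S)/(2m)$. ∎

**Lemma 3.** *The output of* `Cover`$(Y,r,t)$ *joins every pair of $Y$ at distance at most $r$ by a path of length at most $\beta tr$. If $\mathrm{sp}_X(k)\le t$, it has $O(|Y|/\eta)$ edges and weight $O(r|Y|/\eta)$.*

*Proof.* Each $u$ satisfies $\delta(u,h(u))\le2r$ and $\deg h(u)\ge\deg u$. So the graphs $G_j$ are well defined, and their edges have length at most $5r$.

A chosen set $S$ has diameter at most $160tr$. Its shallow-light tree therefore has diameter at most $640tr$. Adding two hub edges gives the path bound. Since $S$ is connected in $G_j$, this tree has weight at most $15r|S|$. It remains to show that the sizes of the chosen sets sum to $O(|Y|/\eta)$.

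The hubs have disjoint neighborhoods, so $G_j$ has at most $N=|Y|/2^j$ vertices. Initially it has at most $2^{j+1}|Y|=2^{2j+1}N$ edges.

Suppose that $m$ edges remain. Then $G_j$ contains a subgraph $Q$ of minimum degree at least $m/N$. This is a $5r$-graph, so Lemma 2 applies with $\lambda=5tr$. It gives a set in a ball of radius $80tr$ with density at least $\eta m/(2N)$. A single edge gives density $1/2$.

Charge $|S|/e(S)$ to each edge deleted with the chosen set $S$. The $l$-th edge from the end is charged at most $\min\{2,\,2N/(\eta l)\}$. The total for $G_j$ is thus $O((j+1)N/\eta)$. Summing $(j+1)|Y|/(2^j\eta)$ over $j$ completes the proof. ∎

## 4 The Cluster-Greedy Spanner is Sparse and Light

By Lemma 3, the size is controlled by $\sum_i|Y_i|$ and the weight by $\sum_ir_i|Y_i|$. The next two lemmas bound these sums in every metric space.

**Lemma 4.** $\sum_i|Y_i|\le8|X|$.

*Proof.* The graph of unresolved pairs has no isolated vertex in $Y_i$. So $Y_i$ can be partitioned into stars with at least two vertices each. Each star has diameter at most $2r_i=2^{i+4}$, and hence contains at most one point of $N_{i+4}$. Thus $|Y_i|\le2(|N_i|-|N_{i+4}|)$, and the sum telescopes. ∎

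**Lemma 5.** $\sum_ir_i|Y_i|=O(w(\mathrm{MST}(X)))$.

*Proof.* Let $\Gamma_i$ consist of the MST together with an edge of length $r_l$ for every pair unresolved at a level $l<i$. We regard its edges as intervals. On $X$ we have $\delta\le\delta_{\Gamma_i}$. By Lemma 3, at the start of level $i$ we also have $\delta_H\le\beta t\,\delta_{\Gamma_i}$. Hence every pair unresolved at level $i$ satisfies
$$\delta_{\Gamma_i}(x,y)>18r_i.\tag{2}$$

A *scaffold at level $i$* consists of a finite rooted metric tree $T$, a 1-Lipschitz map $\phi:T\to\Gamma_i$, and an *anchor* $a(x)\in T$ for each $x\in X$, such that
$$\delta_{\Gamma_i}(x,\phi(a(x)))\le2^i/4.$$
Write $|T|$ for the total length of $T$. The MST is a scaffold at every level, and a scaffold at one level is also a scaffold at all later levels.

Suppose $Y_i\ne\emptyset$. We turn a scaffold $T$ at level $i$ into a scaffold $T'$ at level $i+8$ with
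$$r_i|Y_i|=O(|T|-|T'|+r_i).\tag{3}$$
This suffices. The differences telescope along each residue class modulo 8. Moreover, (2) shows that $Y_i\neq\emptyset$ only when $r_i<w(\mathrm{MST}(X))$, so the terms $r_i$ form a geometric sum. Put $\rho=r_i$ and $\epsilon=2^i/4=\rho/32$.

*Pruning.* Let $T^-$ consist of the root and all points of $T$ that have a descendant at distance at least $\rho$. This is a subtree. Let $b(x)$ be its nearest point to $a(x)$, so that $\delta_T(a(x),b(x))\le\rho$. Put $L=|T|-|T^-|$.

Below each non-root leaf of $T^-$, length at least $\rho$ was removed. *Mark* the root, leaves and branch points of $T^-$. There are at most $2L/\rho+1$ of them.

*Exchanges.* Start with $T'=T^-$. We will delete open arcs of length $10\rho$ and mark their endpoints. At any time, let $b'(y)=b(y)$ if this point has not been deleted. Otherwise, let $b'(y)$ be the nearer endpoint of the deleted arc containing $b(y)$.

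Scan the points $x\in Y_i$. Skip $x$ if $b(x)$ is within distance $10\rho$ of a marked point, measured in $T^-$. Otherwise, choose an unresolved pair $\{x,y\}$.

The ball of radius $10\rho$ about $b(x)$ in $T^-$ is an arc without marked points, so earlier exchanges have not touched it. The point $b'(y)$ lies outside this ball. Indeed, otherwise
$$\delta_{\Gamma_i}(x,y)\le(\epsilon+\rho)+10\rho+5\rho+(\rho+\epsilon)<18\rho,$$
contrary to (2).

Delete the interior of the first $10\rho$ of the path from $b(x)$ to $b'(y)$ in $T'$. Then join $b(x)$ to $b'(y)$ by a new arc of length $9\rho$. The result is again a tree. The map $\phi$ extends to the new arc, because the edge $xy$ of $\Gamma_{i+1}$ gives a route of length at most
$$(\rho+\epsilon)+\rho+(\epsilon+6\rho)\le9\rho$$
between the images of its endpoints. Mark $b'(y)$ and both endpoints of the deleted arc. Marked points are never deleted later.

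Suppose that $m$ exchanges take place. Then $|T|-|T'|=L+m\rho$, and the number of marked points is $M\le2L/\rho+1+3m$. Use the final points $b'(x)$ as new anchors. Their error is at most $\epsilon+6\rho\le2^{i+8}/4$, so $T'$ is a scaffold at level $i+8$.

*Counting.* The old anchors of distinct points of $N_i$ are more than $2^i-2\epsilon=2\epsilon$ apart in $T$. Thus the balls of radius $\epsilon$ about $a(x)$, for $x\in Y_i$, are disjoint, and each has length at least $\epsilon$.

At the end of the scan, every $b(x)$ with $x\in Y_i$ is within $10\rho$ of a marked point. So these balls lie in the union of $T\setminus T^-$ and the $11\rho$-neighborhood of the marked points in $T^-$. The marked points cut $T^-$ into $M-1$ arcs, so that neighborhood has length at most $22\rho M$. Consequently,
$$\epsilon|Y_i|\le L+22\rho M\le66(L+m\rho)+22\rho,$$
which is (3). ∎

**Theorem 3 (Slow walks give good spanners).** *For every $t\ge1$,* `Cluster-Greedy`$(X,t)$ *returns an $O(t)$-spanner. If $X$ has doubling dimension at most $d$ and $\mathrm{sp}_X(k)\le t$, the spanner has $O(2^{24d/k}|X|)$ edges and lightness $O(2^{24d/k})$.*

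*Proof.* Size and lightness follow from Lemmas 3, 4 and 5.

After level $i$, every pair of $N_i$ at distance at most $r_i$ has a path of length at most $18\beta tr_i$. Consider $x,y$ with $2^i<\delta(x,y)\le2^{i+1}$. Put $x_0=x$, and choose $x_l\in N_l$ within distance $2^l$ of $x_{l-1}$. Define $y_l$ in the same way. Then $\delta(x_i,y_i)\le6\cdot2^i\le r_i$, and $x_l,x_{l+1}$ are points of $N_l$ at distance at most $r_l$. Hence
$$\delta_H(x,y)\le18\beta t\Big(r_i+2\sum_{l<i}r_l\Big)=O(t\,\delta(x,y)).\qquad∎$$

**Corollary 1.** *There is an absolute constant $\mu_0\ge9$ with the following property. Given $X$ and $\mu\ge\mu_0$, one can find in polynomial time a spanner with at most $\mu|X|$ edges, lightness at most $\mu$, and stretch $O(\mathrm{sp}_X(\lceil d/\log\mu\rceil))$.*

*Proof.* Run the algorithm for $t=1,2,4,\dots$, and return the first output that meets both budgets. Put $k=\lceil d/\log\mu\rceil$. Once $t\ge\mathrm{sp}_X(48k)$, Theorem 3 gives $O(\sqrt\mu\,|X|)$ edges and lightness $O(\sqrt\mu)$. These meet the budgets if $\mu_0$ is large enough. Finally, $\mathrm{sp}_X(48k)\le48\,\mathrm{sp}_X(k)$. ∎

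**Remark.** Taking $d=\log n$ and $\mu=\mu_0n^{1/k}$ gives the first claim of Section 1.3. The algorithm is told neither $d$ nor the speed.

## 5 The Optimality Argument

Fix a transport-closed family $\mathcal F$ with exponent $p$. We will place a graph of high girth inside $\mathcal F$ so that its edges are short and its distant vertices stay far apart.

We use two immediate bounds on the distance between multisets in a symmetric power. It is at least the smallest distance between a point of one and a point of the other. It is at most the longest edge of any perfect matching between them.

**Lemma 6.** *For every finite connected graph $G=(V,E)$, the space $(V,\delta_G^{1/p})$ belongs to $\mathcal F$.*

*Proof.* The cube $\{0,1\}^E$ with the $\ell_p$ metric belongs to $\mathcal F$. Identify its points with sets of edges. Fix $o\in V$, and let $A_v$ consist of the edge sets whose set of odd-degree vertices is $\{o\}\triangle\{v\}$. The sets $A_v$ are cosets of the cycle space, so they have equal size.

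For $u\ne v$, the sum modulo 2 of a member of $A_u$ and a member of $A_v$ contains a $u$–$v$ path. It thus has at least $\delta_G(u,v)$ edges. Conversely, adding a fixed shortest $u$–$v$ path is a bijection from $A_u$ to $A_v$. So their matching distance is exactly $\delta_G(u,v)^{1/p}$. ∎

Lemma 6 separates vertices at graph distance $j$ only by $j^{1/p}$. The next lemma achieves the full speed of the family.

**Lemma 7.** *Let $G$ be a finite connected graph with at least one edge, let $j\ge1$, and put $s=\mathrm{sp}_{\mathcal F}(j)/4$. There is a space $Y=(V(G),\delta_Y)\in\mathcal F$ such that*

- *(a) $\delta_Y(u,v)\ge1$ whenever $u\ne v$;*
- *(b) $\delta_Y(u,v)\le2$ whenever $uv\in E(G)$;*
- *(c) $\delta_Y(u,v)\ge s$ whenever $\delta_G(u,v)\ge j$.*

*Proof.* After scaling, there are $X\in\mathcal F$, a 1-graph $Q$ in $X$, and $j'\le j$ such that the stationary walk on $Q$ has $f(j')\ge2s$, where $f(a)=\mathbb E\,\delta(Z_0,Z_a)$.

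Sum the inequalities $f(j')\le f(a)+f(j'-a)$ over $0\le a\le j'$. This gives $\frac1{j'}\sum_{a=1}^{j'}f(a)\ge s$. By Jensen's inequality, for every $L\ge j$,
$$\sum_{a=1}^{L}\frac{\mathbb E\,\delta(Z_0,Z_a)^p}{a}\ \ge\ \frac1{j'}\sum_{a=1}^{j'}f(a)^p\ \ge\ s^p.\tag{4}$$
We will realize the left-hand side as the $p$-th power of a distance in a finite cover of $G$.

*Step 1: the walk as a random permutation.* Let $\Omega$ be the set of directed edges of $Q$, and let $x(\omega)\in X$ be the tail of $\omega$. Define
$$P(\omega,\omega')=\frac1{\deg x(\omega)\,\deg x(\omega')}$$
if the two tails are adjacent, and $P(\omega,\omega')=0$ otherwise. The matrix $P$ is symmetric and stochastic. If its chain starts from the uniform distribution, the sequence of tails is the stationary walk on $Q$.

By Birkhoff's theorem, there is a random permutation $\sigma$ of $\Omega$ with $\Pr[\sigma(\omega)=\omega']=P(\omega,\omega')$. By symmetry, $\sigma^{-1}$ has the same transition probabilities.

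*Step 2: permutations on a cover.* Let $R=\lceil s^p\rceil$. Choose a finite connected covering graph $G_1$ of $G$ with girth greater than $R$. Such a cover exists because free groups are residually finite. Orient its edges arbitrarily.

For $\theta\in(0,1]$, make each edge of $G_1$ *active* independently with probability $\theta$. Give each active edge an independent copy of $\sigma$, and give every other edge the identity. An *assignment* $w$ records the active edges and the permutations $\sigma_e^w$. Define its mass by
$$m(w)=\int_0^1\Pr\nolimits_\theta[w]\,\frac{d\theta}\theta.$$
Let $\mathcal W$ be the finite set of possible assignments with at least one active edge. Their masses are positive and finite. For any $L$ distinct edges and any $1\le a\le L$, the assignments with exactly $a$ active edges among them have total mass
$$\int_0^1\binom La\theta^{a-1}(1-\theta)^{L-a}\,d\theta=\frac1a.\tag{5}$$

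Form a graph whose vertices are the pairs $(u,\pi)$, where $u\in V(G_1)$ and $\pi=(\pi_w)_{w\in\mathcal W}$ is a tuple of permutations of $\Omega$. For each oriented edge $e=(u,v)$, join $(u,\pi)$ to $(v,(\sigma_e^w\circ\pi_w)_w)$. Let $G_2$ be a connected component. It is a finite cover of $G_1$, and hence of $G$.

For vertices $\tilde u=(u,\pi)$ and $\tilde v=(v,\pi')$ of $G_2$, put
$$\rho(\tilde u,\tilde v)^p=\delta_{G_2}(\tilde u,\tilde v)+\sum_{w\in\mathcal W}\frac{m(w)}{|\Omega|}\sum_{\omega\in\Omega}\delta\big(x(\pi_w(\omega)),\,x(\pi'_w(\omega))\big)^p.$$
This is a subspace of an $\ell_p$-product of $(V(G_2),\delta_{G_2}^{1/p})$ and scaled copies of $X$. By Lemma 6, it belongs to $\mathcal F$.

*Step 3: distances in the cover.* Suppose $\delta_{G_2}(\tilde u,\tilde v)=L\le R$. A shortest path projects to a non-backtracking walk in $G_1$. By the girth of $G_1$, this walk uses $L$ distinct edges.

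For every $w$, the point $\pi_w(\omega)$ is uniform when $\omega$ is uniform. If $a$ of the $L$ edges are active, then $\pi'_w(\omega)$ is obtained from it by $a$ independent steps of $P$. Thus (5) gives
$$\rho(\tilde u,\tilde v)^p=L+\sum_{a=1}^L\frac{\mathbb E\,\delta(Z_0,Z_a)^p}{a}.$$
For $L=1$ this is at most 2. For $j\le L\le R$ it is at least $s^p$, by (4). If $L>R$, the first term in the definition of $\rho^p$ already exceeds $s^p$.

*Step 4: returning to $G$.* Represent each $u\in V(G)$ by its fiber in $G_2$. The fibers have equal size, so they are points of a symmetric power of $(V(G_2),\rho)$. Let $Y$ be the resulting subspace.

Distinct fibers are disjoint, which gives (a). An edge of $G$ lifts to a perfect matching between fibers, which gives (b). Any lifts of $u$ and $v$ are at graph distance at least $\delta_G(u,v)$, which gives (c). ∎

The cover $G_2$ may be enormous, but $Y$ has only as many points as $G$.

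**Lemma 8.** *Let $G$ be a connected $n$-vertex graph of girth greater than $4j$. Let $Y$ be a metric on $V(G)$ satisfying (a)–(c) for some $s$. If $t<s/3$, then every Steiner $t$-spanner of $Y$ has at least $|E(G)|$ edges, and every $t$-spanner has lightness at least $|E(G)|/(2n)$.*

*Proof.* Let $H$ be a Steiner $t$-spanner. For each vertex $z$ of $H$, let $c(z)$ be a nearest point of $Y$ in $H$, with $c(z)=z$ for $z\in Y$.

Assign a vector in $\mathbb F_2^{E(G)}$ to each edge $zz'$ of $H$. If $\delta_G(c(z),c(z'))\le2j$, take the indicator vector of the unique shortest path between these two points in $G$. Otherwise, take zero.

Fix $uv\in E(G)$, and take a $u$–$v$ path in $H$ of length at most $2t$. Each vertex $z$ on it satisfies $\delta_H(z,c(z))\le t$, so $\delta_Y(u,c(z))\le3t<s$. By (c), all these points $c(z)$ lie within graph distance $j$ of $u$. This ball induces a tree in $G$, and its paths are the unique shortest paths between their endpoints.

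The vectors along the $u$–$v$ path therefore sum to an edge set of this tree whose odd-degree vertices are $u$ and $v$. The only such set is $\{uv\}$. Hence the vectors span $\mathbb F_2^{E(G)}$, and $H$ has at least $|E(G)|$ edges.

If $H$ has no Steiner vertices, each of its edges has weight at least 1, by (a). By (b), the MST of $Y$ has weight at most $2n$. ∎

We also need the usual greedy construction of graphs of high girth.

**Lemma 9.** *Let $\mu\ge9$ and $k=\lceil\log n/\log\mu\rceil\ge10$. For some integer $j\ge k/17$, there is a connected $n$-vertex graph of girth greater than $4j$ with more than $2\mu n$ edges.*

*Proof.* Put $j=\lfloor(k-2)/8\rfloor$ and $D=\lfloor8\mu\rfloor+1\le\mu^2$. Take an edge-maximal graph with maximum degree at most $D$ and girth greater than $4j$. By maximality, its vertices of degree less than $D$ are pairwise within distance $4j-1$. So there are at most $D^{4j}\le\mu^{8j}\le n/2$ of them. The graph thus has at least $Dn/4>2\mu n$ edges. Join its components by bridges. ∎

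**Theorem 4 (Cluster-greedy is existentially optimal).** *There is an absolute constant $C$ with the following property. Let $\mathcal F$ be transport-closed, let $n\ge2$ and $\mu\ge\mu_0$, and put $k=\lceil\log n/\log\mu\rceil$.*

1. *Let $X\in\mathcal F$ have doubling dimension at most $\log n$; in particular, $X$ may be any $n$-point member. The algorithm of Corollary 1 returns a spanner of $X$ with at most $\mu|X|$ edges, lightness at most $\mu$, and stretch at most $C\,\mathrm{sp}_{\mathcal F}(k)$.*
2. *For some $n$-point $Y\in\mathcal F$, every Steiner spanner with at most $\mu n$ edges, and every spanner with lightness at most $\mu$, has stretch at least $\mathrm{sp}_{\mathcal F}(k)/C$.*
3. *Every scheme that stores each $n$-point member of $\mathcal F$ in at most $\mu n$ bits, and estimates all its distances, has stretch at least $\mathrm{sp}_{\mathcal F}(k)/C$.*

*Proof.* Part 1 is Corollary 1. If $k<10$, parts 2 and 3 hold because $\mathrm{sp}_{\mathcal F}(k)<10$ and stretch is at least 1.

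Otherwise, take $G$ and $j$ from Lemma 9, and take $Y$ from Lemma 7. By Observation 1,
$$s=\mathrm{sp}_{\mathcal F}(j)/4\ge\mathrm{sp}_{\mathcal F}(k)/68.$$
Part 2 now follows from Lemma 8.

For part 3, fix a spanning tree of $G$, and apply Lemma 7 to each subgraph $G'$ containing it. For $uv\in E(G)$, the resulting distance is at most 2 if $uv\in G'$. If $uv\notin G'$, it is at least $s$, by the girth of $G$. Estimates of stretch less than $s/2$ therefore determine $G'$. There are $2^{|E(G)|-n+1}>2^{\mu n+1}$ such subgraphs, so $\mu n$ bits do not suffice. ∎

**Remark.** In a transport-closed family, size and lightness have the same tradeoff with stretch, up to a constant factor in the stretch. Part 1 also applies to arbitrarily large members of bounded doubling dimension, and the instance in part 2 has doubling dimension at most $\log n$. So the tradeoff is optimal as a function of the dimension as well.

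## 6 Tradeoffs in Concrete Spaces

Corollary 1 and the bound $\mathrm{sp}_X(k)\le Mk^{1/q}$ give the following.

**Corollary 2.** *Let $X$ be a finite subset of a space of Markov type $q$ with constant $M$, and let $X$ have doubling dimension at most $d$. For every integer $k\ge1$, one can find in polynomial time an $O(Mk^{1/q})$-spanner with $O(2^{d/k}|X|)$ edges and lightness $O(2^{d/k})$.*

Together with Theorem 2, this proves the last three rows of the table. At $k=\lceil d\rceil$, it gives stretch $O(Md^{1/q})$ with linear size and constant lightness.

For $1\le q\le2$, let $\mathcal P_q$ be the space of probability measures on $\ell_q$ with finite $q$-th moment, under the Wasserstein-$q$ distance.

**Corollary 3.** *Let $1\le k\le\log n$. The optimal worst-case stretch for $O(n^{1+1/k})$ edges, and also for lightness $O(n^{1/k})$, is*

- *$\Theta(k^{1/q})$ for $n$-point subsets of $\mathcal P_q$;*
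- *$\Theta(\sqrt k)$ for $n$-point subsets of flat tori, and for $n$-point subsets of Alexandrov spaces of nonnegative curvature.*

*Proof.* We begin with the upper bounds. Flat tori have nonnegative curvature, so the second case follows from Theorem 2 and Corollary 2.

For the first case, recall that $(\mathbb R,|x-y|^{q/2})$ embeds isometrically in Hilbert space. Hence $\mathbb R$ and $\ell_q$ have Markov type $q$ with constant 1. Following [ANN18], consider an $r$-graph in $\mathrm{Sym}^m(\ell_q)$, and fix an optimal matching for each edge. Order the starting multiset uniformly at random, and carry the ordering along these matchings.

This is a stationary reversible chain, mapped into the normalized $\ell_q$-product of $m$ copies of $\ell_q$. Its steps have length at most $r$, and its displacement dominates the matching distance. So the speed is at most $k^{1/q}$. Any finite subset of $\mathcal P_q$ can be approximated arbitrarily well by multisets of a common size. It therefore obeys the same speed bound, and Corollary 1 applies.

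For the lower bounds, the proof of Lemma 6 embeds $(V,\delta_G^{1/q})$ isometrically in $\mathcal P_q$. For $q=2$, the same metric also embeds in the flat torus $\mathbb R^E/\Lambda$, where $\Lambda$ consists of the integer vectors whose reduction modulo 2 lies in the cycle space. Indeed, send $v$ to the common class of the members of $A_v$. The shortest vector between the classes of $u$ and $v$ is a signed indicator of a shortest $u$–$v$ path.

These metrics satisfy (a)–(c) with $s=j^{1/q}$. For $\mu=O(n^{1/k})$ and $k\le\log n$, we have $\log n/\log\mu=\Omega(k)$. If this ratio is too small for Lemma 9, then $k=O(1)$ and the claim is trivial. Otherwise, Lemmas 8 and 9 give stretch $\Omega(k^{1/q})$. ∎

**Remark.** By Lemma 6, every transport-closed family contains all finite equilateral spaces. The example of [KP26] therefore shows that the classical greedy spanner can have $n^{1+\Omega(1/t)}$ edges in every such family. Whenever the family has Markov type $q>1$ with a uniform constant, cluster-greedy uses only $O(n^{1+O(1/t^q)})$ edges.
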